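\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\Rot}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\osc}{osc}

\title[Kinetic limits of the magnetic Lorentz model]{Kinetic limits of the magnetic Lorentz model for all weak couplings and for untruncated inverse power potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A test particle moves in the plane among Poisson distributed scatterers, in a uniform magnetic field which may vanish. For short range scatterers of height $\ep^\alpha$ we derive the linear Landau equation for every $\alpha\in(0,1/2]$. For scatterers generating the potential $|x|^{-s}$, without any truncation, we derive the non-cutoff linear Boltzmann equation in the Boltzmann--Grad limit for every $s>1/2$. This is the whole range in which the collision operator exists. The first limit was known with a magnetic field for $\alpha<1/8$. The second was known, with or without the field, for $s>2$ and potentials truncated at a vanishing distance.
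\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a particle of unit mass and charge move in the plane through a Poisson set $\omega$ of fixed scatterers of intensity $\mu_\ep$, in a magnetic field $B\in\R$ normal to the plane. With $v^\perp=(v_2,-v_1)$, its position and velocity obey
\begin{equation}\label{motion}
\dot x=v,\qquad \dot v=Bv^\perp+E(x),\qquad E(x)=-\sum_{c\in\omega}\nabla\psi_\ep(x-c).
\end{equation}
If $T^t_\omega$ is the flow, one seeks a closed equation for the limit as $\ep\to0$ of
\begin{equation}\label{feps}
f_\ep(x,v,t)=\EE\big[f_0(T^{-t}_\omega(x,v))\big].
\end{equation}
For a short range potential $\phi$ the usual scalings are
\begin{equation}\label{scaling}
\psi_\ep(y)=\ep^\alpha\phi(y/\ep),\qquad \mu_\ep=\mu\,\ep^{-1-2\alpha},\qquad 0\le\alpha\le\tfrac12 .
\end{equation}

Suppose first that $B=0$. The value $\alpha=0$ leads to the linear Boltzmann equation \cite{G,S,BBS}, and $\alpha=1/2$ leads to the linear Landau equation \cite{KP,DGL,KR}. Intermediate values also give the Landau equation. This was shown by Desvillettes and Ricci \cite{DR} for $\alpha<1/8$ and by Kirkpatrick \cite{K} in general.

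A magnetic field changes the picture, since a free orbit closes up. For hard disks and $\alpha=0$ the limit has memory \cite{BMHH,NSS}; see \cite{LT,NNS} for the diffusive regime. Marcozzi and Nota \cite{MN} proved that the memory disappears for $0<\alpha<1/8$, where they obtained the Landau equation with a magnetic transport term.

Much less is known for $\psi_\ep(y)=(\ep/|y|)^s$ and $\mu_\ep=\mu/\ep$. Desvillettes and Pulvirenti \cite{DP} derived the non-cutoff linear Boltzmann equation for $s>2$, after truncating the potential at distance $\ep^\gamma$ with $\gamma$ close to $1$. The magnetic version, with $6/7<\gamma<1$, is in \cite{MN}. In these models the particle typically feels one scatterer at a time, and both papers leave the untruncated potential open. Nota, Simonella and Vel\'azquez \cite{NSV} constructed the untruncated force field and predicted its kinetic limits, assuming that successive deflections become independent. For a moving background, Ayi \cite{A} and Egginton and Theil \cite{ET} allow an infinite range, but need faster than exponential decay.

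We prove the Landau limit for all $\alpha\in(0,1/2]$ and all $B$. We also prove the Boltzmann limit for the untruncated potential, for all $s>1/2$ and all $B$. To our knowledge the latter result is new even for $B=0$ and large $s$, and it takes up most of the paper.

The difficulty is that the past trajectory depends on every scatterer, including those still ahead. The dependence is weak, but the instability of the motion amplifies it, so one cannot compare the trajectory with that of a truncated model. We first add to the velocity a white noise of size $\ep^\kappa$, with $\kappa$ very large. The past then depends on a distant group of scatterers only through finitely many multipole moments, and these say almost nothing about any single scatterer. This gives the kinetic limit for the noisy system. We then remove the noise: a noisy trajectory is shadowed by a true trajectory in a slightly displaced configuration, and the displacement almost preserves the Poisson law.

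Several ingredients come from earlier work. The use of transversal self-intersections and of an exploration martingale is due to \cite{DGL}; see also \cite{KR,K}. Correctors are standard in stochastic acceleration problems. The bound on bad events by conservation of mass goes back to \cite{G}, and a priori bounds from an invariant measure are used as in \cite{BGS}. The multipole expansion is the one familiar from \cite{GR}, and the displacement is constructed by Moser's flow method \cite{Mo}.

Section \ref{s:model} states the results, and Section \ref{s:proofs} reduces them to three propositions. These are proved in Sections \ref{s:landau}, \ref{s:noisy} and \ref{s:shadow}. The appendix treats the self-intersections of the limit paths.

\section{The model and main results}\label{s:model}

We write $z=(x,v)$, $\vartheta$ for the polar angle of $v$, and $S_1$ for the unit circle. The rotation by $\theta$ is $\Rot(\theta)$, and $\Rot_v=\Rot(\vartheta)$. The disc of center $y$ and radius $r$ is $D(y,r)$. The parameters $B\in\R$, $\mu>0$ and $T>0$ are arbitrary.

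\subsection{Short range interactions}
We assume the following.
\begin{itemize}
\item[A1)] $\phi\in C^2(\R^2)$ is radial, supported in $\overline{D(0,1)}$, and not identically zero.
\item[A2)] The scaling is \eqref{scaling}, with $0<\alpha\le1/2$.
\item[A3)] $f_0$ is continuous with compact support in $\R^2\times\R^2$.
\end{itemize}
No sign or monotonicity is required of $\phi$. Put
\[
\theta(\rho)=\int_\R\partial_2\phi(u,\rho)\,du,\qquad \xi=\frac\mu2\int_{-1}^1\theta(\rho)^2\,d\rho .
\]
The function $\theta$ is odd, and $\xi>0$ because the Radon transform is injective.

\begin{theorem}\label{th:landau}
Under {\rm A1)--A3)}, $f_\ep$ converges in $L^2\cap L^\infty(\R^2\times S_1)$, uniformly for $t\in[0,T]$, to the solution of
\begin{equation}\label{landau}
(\partial_t+v\cdot\nabla_x+Bv^\perp\cdot\nabla_v)g=\xi\,\Delta_{S_1}g,\qquad g|_{t=0}=f_0 .
\end{equation}
\end{theorem}

\subsection{Long range interactions}
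Here the assumptions are as follows.
\begin{itemize}
\item[B1)] $\psi_\ep(y)=(\ep/|y|)^s$ for all $y\ne0$, where $s>1/2$, and $\mu_\ep=\mu/\ep$.
\item[B2)] $f_0\in L^p(\R^2\times\R^2)$ for some $1\le p<\infty$.
\end{itemize}
The series for $E$ converges absolutely if $s>1$. In general it is understood, as in \cite{NSV}, as the limit of the sums over $|c|<R$. This limit exists almost surely, locally uniformly with all derivatives. Indeed, the compensated sums over distant scatterers form an $L^2$-bounded martingale, and the compensator is $O(R^{-s})$ by symmetry. The field is stationary and, apart from its repulsive singularities, grows at most linearly. So the flow is global and preserves Lebesgue measure.

Let $\Theta(\rho,|v|)$ be the signed deflection by the potential $|y|^{-s}$, at speed $|v|$ and impact parameter $\rho$, with no magnetic field. It is odd in $\rho$. For $\rho>0$,
\[
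|\Theta|=\pi-2\int_0^{u_0}\big(1-u^2-2|v|^{-2}(u/\rho)^s\big)^{-1/2}du,
\]
where $u_0$ is the positive zero of the bracket. Classically, this function is analytic in $\rho>0$, takes values in $(0,\pi)$, and is asymptotic to a positive multiple of $\rho^{-s}$ at infinity.

\begin{theorem}\label{th:boltz}
Under {\rm B1)--B2)}, $f_\ep$ converges in $L^p(\R^2\times\R^2)$, uniformly for $t\in[0,T]$, to the solution of
\begin{equation}\label{boltz}
(\partial_t+v\cdot\nabla_x+Bv^\perp\cdot\nabla_v)f=\mathrm Lf,\qquad f|_{t=0}=f_0,
\end{equation}
where
\[
\mathrm Lf(v)=\mu|v|\lim_{R\to\infty}\int_{-R}^R\big[f\big(\Rot(\Theta(\rho,|v|))v\big)-f(v)\big]\,d\rho .
\]
\end{theorem}

\begin{remark}
The range of $s$ is optimal: for $s\le1/2$ we have $\int\Theta^2d\rho=\infty$, and $\mathrm Lf$ diverges already for $f(v)=v_1$. Theorem \ref{th:boltz} involves an integration over the speed, whereas Theorem \ref{th:landau} and the results of \cite{MN} are stated at speed one. We do not obtain rates of convergence.
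\end{remark}

\section{Proofs}\label{proofs}\label{s:proofs}

\subsection{The limit processes and fresh blocks}
The limit process $\bar z=(\bar x,\bar v)$ has constant speed, and $\dot{\bar x}=\bar v$. In the short range case $\bar\vartheta(t)=\vartheta_0-Bt+\sqrt{2\xi}\,\beta(t)$, with $\beta$ a Brownian motion. In the long range case
\begin{equation}\label{levy}
\bar\vartheta(t)=\vartheta_0-Bt+\lim_{R\to\infty}\sum_{(t_i,\rho_i)\in\Xi,\ t_i\le t,\ |\rho_i|\le R}\Theta(\rho_i,|v_0|),
\end{equation}
where $\Xi$ is a Poisson process of intensity $\mu|v_0|\,dt\,d\rho$. By Doob's inequality the limit is almost surely uniform along $R=2^k$.

Time reversal amounts to changing the signs of $v$ and $B$. The solutions of \eqref{landau} and \eqref{boltz} are given by \eqref{feps}, with the flow replaced by the reversed limit process. At each speed these semigroups preserve $C_c^\infty$ in $(x,\vartheta)$, which gives uniqueness by duality. So it suffices to study forward trajectories.

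A \emph{crossing} is a pair $t'<t$ with $\bar x(t')=\bar x(t)$. We call a path \emph{regular} if $\bar v$ never jumps to $-\bar v$ and if, at each crossing, $\bar v$ is continuous at both times and the two velocities are not parallel. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{l:regular}
Both limit processes are almost surely regular. For every $t_1>0$,
\[
\EE\int_{t_1}^T\one\big(|\bar x(t)-\bar x(0)|\le h\big)\,dt=o(h)\qquad(h\to0).
\]
The initial speed may be random in a compact subset of $(0,\infty)$.
\end{lemma}

\begin{lemma}\label{l:tame}
Let $\bar z$ be regular on $[0,T]$, and let $0<\lambda_\ep\le\lambda'_\ep\to0$. Let $x_\ep$ be paths on $[0,T_\ep]$ with uniformly bounded velocities $v_\ep$, such that $x_\ep(0)\to\bar x(0)$ and $T_\ep\to T_*\le T$. Suppose that
\begin{equation}\label{conv}
\sup\big\{|v_\ep(t)-\bar v(\gamma_\ep(t))|:\ t\in[0,T_\ep]\setminus\mathcal C_\ep\big\}\to0,
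\end{equation}
where $|\mathcal C_\ep|=o(\lambda_\ep)$ and the $\gamma_\ep$ are increasing homeomorphisms of $[0,T]$ converging to the identity.

Then there are $N=N(\bar z)$ and, for small $\ep$, sets $\Sigma_\ep$ of at most $N$ times with the following property. If $\lambda\in[\lambda_\ep,\lambda_\ep']$, $t\notin\mathcal C_\ep$ and $\operatorname{dist}(t,\Sigma_\ep)>N\lambda$, then for all $t'$
\begin{equation}\label{straight}
|x_\ep(t')-x_\ep(t)|\le\lambda\quad\Longrightarrow\quad|x_\ep(t')-x_\ep(t)-(t'-t)v_\ep(t)|\le\lambda/100 .
\end{equation}
Each point of $\Sigma_\ep$ is either the preimage under $\gamma_\ep$ of one of $N$ fixed jump times of $\bar v$, or within $o(1)$ of a time belonging to a crossing of $\bar x|_{[0,T_*]}$.
\end{lemma}

Suppose that $|x_0|\le L$, and put $\K=\{|x|\le L+3T,\ |v|\le3\}$. Given $\tau>0$, divide time into \emph{blocks} $I_j=[j\tau,(j+1)\tau)$. For $j\ge1$ let $u=(j-1)\tau$ and
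\[
\mathcal S_j=\{x(u)+tv(u):\ \tau\le t\le2\tau\}.
\]
We call $I_j$ \emph{fresh} if $z([0,u])\subset\K$, $|v(u)|\ge1/2$, and $x([0,u])$ is at distance at least $\tau/10$ from $\mathcal S_j$. The block $I_0$ is not fresh.

The distance condition follows from \eqref{straight} at $t=u$ with $\lambda=10\tau$. So, under the hypotheses of Lemma \ref{l:tame}, and if the conditions on $\K$ and on the speed hold and no multiple of $\tau$ lies in $\mathcal C_\ep$,
\begin{equation}\label{few}
\text{every non-fresh block starting in $[0,T_\ep]$ is within $O(N\tau)$ of $\Sigma_\ep\cup\{0\}$.}
\end{equation}
In particular the number of these blocks is bounded in terms of $\bar z$ alone.

\subsection{Proof of Theorem \ref{th:landau}}

\begin{proposition}\label{p:landau}
Under {\rm A1)--A2)}, the trajectory starting from $(0,e_1)$ converges in law to $\bar z$ in $C([0,T];\R^4)$.
\end{proposition}

Let $(X_\ep,V_\ep)$ be the backward trajectory from $(0,e_1)$. By Euclidean invariance,
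\[
f_\ep(x,v,t)=\EE f_0\big(x+\Rot_vX_\ep(t),\Rot_vV_\ep(t)\big),\qquad v\in S_1.
\]
The map $(X,V)\mapsto f_0(x+\Rot_vX,\Rot_vV)$ is bounded and continuous from $\R^4$ to $L^2\cap L^\infty(\R^2\times S_1)$. The theorem follows from Proposition \ref{p:landau} and Skorokhod's representation. \qed

\subsection{Proof of Theorem \ref{th:boltz}}
We modify $\psi_\ep$ in the disc where it exceeds $100$, so that it becomes smooth and radially nonincreasing and keeps the form $\psi_1(\cdot/\ep)$. With probability tending to one, the trajectories considered below never reach these discs; see \eqref{energy}. With a planar Brownian motion $\beta$ independent of everything else, consider
\begin{equation}\label{noisy}
dx=v\,dt,\qquad dv=(Bv^\perp+E(x))\,dt+\sigma\,d\beta,\qquad\sigma=\ep^\kappa .
\end{equation}
In the next two propositions the initial point is independent of $\omega$. It has a density bounded uniformly in $\ep$ and supported in $\{|x|\le L,\ 1\le|v|\le2\}$, and it converges in law.

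\begin{proposition}\label{p:noisy}
Fix $\kappa\ge200$. If $t_\ep\to t$ in $[0,T]$, the solution of \eqref{noisy} satisfies $z(t_\ep)\to\bar z(t)$ in law.
\end{proposition}

\begin{proposition}\label{p:shadow}
If $\kappa$ is large enough, the laws of the solutions of \eqref{motion} and \eqref{noisy} in $C([0,T];\R^4)$ are at Prokhorov distance $o(1)$.
\end{proposition}

The maps $f_0\mapsto f_\ep(t)$ and $f_0\mapsto f(t)$ are contractions of $L^p$, so we may take $f_0\ge0$ continuous with compact support. Let $t_\ep\to t$. The two propositions, applied along subsequences, give
\[
\int g_\ep\,\big(f_\ep(t_\ep)-f(t_\ep)\big)\,dz\to0
\]
for any $0\le g_\ep\le1$ supported in $\{|x|\le L,\ 1\le|v|\le2\}$. Choosing for $g_\ep$ the indicators of the sets where the difference is positive or negative gives $L^1$ convergence on this set. A change of the unit of time only multiplies $\ep$, $\mu$ and $B$ by constants. Hence we have $L^1$ convergence on every compact subset of $\{v\ne0\}$. The two functions are nonnegative, bounded and of equal mass, so convergence in $L^1$ and in $L^p$ follows. \qed

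\section{Proof of Proposition \ref{p:landau}}\label{s:landau}

Let $\varsigma\le T$ be the first time at which more than $\log^2\ep$ scatterers lie within distance $\ep$ of $x(t)$, with $\varsigma=T$ if there is none. Before $\varsigma$, conservation of energy and \eqref{motion} give
\begin{equation}\label{weak}
\big||v|-1\big|+\ep|\dot v|\le C\ep^\alpha\log^2\ep .
\end{equation}
Since $\alpha\le1/2$, a disc of radius $2\ep$ contains $O(1)$ scatterers on average. A union bound shows that $\PP(\varsigma<T)\to0$.

Let $\F_t$ be generated by the scatterers within distance $\ep$ of $x([0,t])$. Scatterers outside this explored region do not affect the motion up to time $t$. Given $\F_t$, they therefore form a Poisson process of intensity $\mu_\ep$.

Put $n(v)=-v^\perp/|v|^2$, so that $\dot\vartheta=-B+n(v)\cdot E$, and define
\[
q(y,v)=-\int_0^\infty n(v)\cdot\nabla\psi_\ep(y+uv)\,du,\qquad Q(x,v)=\sum_{|c-x|<\ep}q(x-c,v).
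\]
For $|y|\le\ep$ and $|v|$ near $1$ we have $|q|+|\nabla_vq|\le C\ep^\alpha$. A term of $Q$ vanishes when its scatterer leaves $D(x,\ep)$. It equals $\ep^\alpha\theta(\rho)/|v|^2$ when the scatterer enters with impact parameter $\ep\rho$. Summing over the entrances $(t_i,\rho_i)$,
\begin{equation}\label{corrector}
d(\vartheta+Q)=-B\,dt+\sum_i\frac{\ep^\alpha\theta(\rho_i)}{|v|^2}\,\delta_{t_i}+(E+Bv^\perp)\cdot\nabla_vQ\,dt .
\end{equation}
We use blocks of length $\tau=100\ep$.

\emph{The entrances.} Let $t<\varsigma$ belong to a fresh block $I_j$. By \eqref{weak}, $x(t)$ is within $o(\ep)$ of $\mathcal S_j$. Also $|x(\cdot)-c|^2$ is strictly convex on $[(j-1)\tau,t]$ whenever $|c-x(t)|=\ep$. So no point of the leading half of $\partial D(x(t),\ep)$ was explored before $t$. The entrances therefore have predictable intensity $\mu\ep^{-2\alpha}|v|\,dt\,d\rho$ on $|\rho|<1$.

Let $M_\ep$ be the sum of the jumps in \eqref{corrector} over fresh blocks before $\varsigma$, completed at all other times by the increments of an independent Brownian motion of variance $2\xi t$. Since $\theta$ is odd, $M_\ep$ is a martingale. Its jumps are $O(\ep^\alpha)$ and its predictable variation is $2\xi t+o(1)$. These properties imply that $M_\ep$ converges in law to $\sqrt{2\xi}\,\beta$ \cite[Theorem 7.1.4]{EK}.

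\emph{The last term of \eqref{corrector}.} Let $I_j$ be fresh with $(j-1)\tau<\varsigma$, and let $n_j$ count the scatterers within $2\ep$ of $\mathcal S_j$. Given $\F_{(j-1)\tau}$, it is Poisson with mean $O(\ep^{1-2\alpha})$, so each of its moments is $O(\ep^{1-2\alpha})$. The magnetic part contributes at most $C\ep^{1+\alpha}n_j$ per block. Its total expectation is $O(\ep^{1-\alpha})$.

Let $X_j$ be the integral of $E\cdot\nabla_vQ$ over $I_j\cap[0,\varsigma]$. Let $\bar X_j$ be the same integral along the whole segment $\mathcal S_j$, at the constant velocity $v((j-1)\tau)$. Both are bounded by $C\ep^{2\alpha}n_j^2$, even with absolute values inside the integrals. The sum of the squares of these bounds has expectation $O(\ep^{2\alpha})$, so any single block is negligible.

Reflecting the scatterers in the line through $\mathcal S_j$ changes the sign of $\bar X_j$. Hence $\EE[\bar X_j|\F_{(j-1)\tau}]=0$. If $(j+1)\tau\le\varsigma$, then
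\[
|X_j-\bar X_j|\le o(1)\,\ep^{2\alpha}n_j^2 .
\]
This follows from \eqref{weak}, the uniform continuity of $\nabla^2\phi$, and the fact that the two motions disagree about $\one(|x-c|<\ep)$ only for a time $o(\ep)$. At most two other blocks are concerned. Thus $\sum_j\EE|\EE[X_j|\F_{(j-1)\tau}]|\to0$. The centered variables with $j$ even, and those with $j$ odd, are martingale differences of total variance $O(\ep^{2\alpha})$. By Doob's inequality, the integral of the last term of \eqref{corrector} over fresh blocks tends to zero uniformly, in probability.

\emph{Conclusion.} Let $S_J$ be the smaller of $T$ and the starting time of the $(J+1)$-th non-fresh block. Before $\varsigma$, both $Q$ and the change of $\vartheta$ in one block are $o(1)$. So, for each $J$,
\[
\sup_{t\le S_J}|\vartheta(t)+Bt-M_\ep(t)|\to0\quad\text{in probability}.
\]
Pass to a subsequence and a Skorokhod representation on which these convergences are almost sure. Then \eqref{conv} holds with $T_\ep=S_J$ and $\mathcal C_\ep=\emptyset$. By Lemma \ref{l:regular} and \eqref{few}, the number of non-fresh blocks starting in $[0,S_J]$ is eventually bounded independently of $J$. For larger $J$ this forces $S_J=T$. \qed

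\section{Proof of Proposition \ref{p:noisy}}\label{s:noisy}

Until Section \ref{ss:cross} we allow initial speeds in $[3/4,5/2]$. Put $\Lambda=D(0,L+3T+10)$ and
\[
a=\min\{s,3/4\},\qquad r_*=\ep^{0.99},\qquad\ell_k=\ep^{1/2-k\delta},
\]
where $\delta>0$ is small enough in terms of $a$. Let $\tau_0$ be the power of $2$ in $[\ell_3,2\ell_3)$. We have $|\nabla^k\psi_\ep(y)|\le C_k\ep^a(\ep+|y|)^{-a-k}$. The notation $X\la Y$ means $X\le C\ep^{-C_0\delta}Y$, with a numerical constant $C_0$.

An event is \emph{negligible} if its probability is $O(\ep^m)$ for every $m$. The quantities we integrate have second moments bounded by a power of $1/\ep$, so we discard negligible events freely. One of them is $\sup|\beta|>1/\ep$. In the variables $(x,v-\sigma\beta)$, \eqref{noisy} is then an ordinary differential equation with forcing $O(\sigma/\ep)$. The forcing contributes $O(\ep^{100})$ to the pathwise estimates of this section, and we omit these terms.

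For each noise path the flow $\Phi^t$ preserves volume and commutes with translations of the particle and the scatterers. In particular,
\begin{equation}\label{liouville}
\EE\,G(z(t),\omega)\le C\int\EE\,G(z,\omega)\,dz\qquad(G\ge0).
\end{equation}
We also use Mecke's formula $\EE\sum_{c\in\omega}G(c,\omega\setminus c)=\mu_\ep\int\EE\,G(c,\omega)\,dc$ \cite[Theorem 4.1]{LP}.

\subsection{The field and the encounters}
Take a smooth radial $\chi$, equal to $1$ on $D(0,1/2)$ and supported in $D(0,1)$. Set
\[
\psi_{<r}=\chi(\cdot/r)\psi_\ep,\qquad\psi_{\ge r}=\psi_\ep-\psi_{<r},\qquad\psi_r=\psi_{<2r}-\psi_{<r},
\]
and let $E_{<r}$, $E_{\ge r}$, $E_r$ be the corresponding fields. If $s\le1$, we choose $\chi$ so that $\int\chi(y)|y|^{2j-s}dy=0$ for the integers $0\le j\le1/\delta$. By homogeneity, for $r\ge\ep$,
\begin{equation}\label{moments}
\int p\,\nabla\psi_r=0\quad\text{for all polynomials $p$ of degree at most $1/\delta$}\qquad(s\le1).
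\end{equation}

\begin{lemma}\label{l:field}
Outside a negligible event, the following hold for $r=\sqrt\ep$ and for all $r=2^j\ep\in[\sqrt\ep,1]$. Every disc of radius $r$ centered in $\Lambda$ contains at most $\ep^{-1-\delta}r^2$ scatterers, and every such disc of radius $\ep^{(1-\delta)/2}$ contains at least one. On $\Lambda$,
\[
|\nabla^kE_{\ge r}|\le\ep^{a-1/2-\delta}r^{-a-k}\qquad(k\le4),
\]
and the potential of $E_{\ge r}$ oscillates by at most $\ep^{a-1/2-\delta}$. Moreover, $\EE|E(0)|+\EE|E_{\ge\ep}(0)|\le C\ep^{(a-1)/2}$.
\end{lemma}

\begin{proof}
The counts follow from Poisson tail bounds. For $r\ge\sqrt\ep$, the field $E_r(x)$ is a centered Poisson sum of about $r^2/\ep$ terms. Rosenthal's inequality gives, for all $p$ and $k$,
\[
\|\nabla^kE_r(x)\|_{L^p(\PP)}\le C_{p,k}\,\ep^{a-1/2}r^{-a-k}.
\]
The centered potential obeys the same bound with $k=-1$, which we use for $r\le1$. Apply Sobolev's inequality on squares of side $\min(r,1)$, take $p$ large, and sum over squares and scales. For the last assertion, estimate $E_{<\sqrt\ep}$ by absolute values.
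\end{proof}

Consequently, on $\Lambda$, the scatterers at distance at least $d\le\sqrt\ep$ from $x$ contribute
\begin{equation}\label{far}
\la\ep^ad^{-a-1-k}\quad\text{to}\quad\nabla^kE(x).
\end{equation}
With a suitable additive constant, the potential $U$ of $E$ satisfies, uniformly on $\Lambda$,
\begin{equation}\label{energy}
U(x)=\sum_{|c-x|\le r_*}\psi_\ep(x-c)+o(1).
\end{equation}
An \emph{encounter} with $c$ is a maximal time interval on which $|x-c|<2r_*$, provided that $|x-c|\le r_*$ at some time in it.

\begin{lemma}\label{l:enc}
The following hold with probability tending to one.
\begin{itemize}
\item[(i)] The path stays in $\K$, and $|v|=|v_0|+o(1)$ outside the encounters. The encounters have total duration at most $\ep^{0.9}$. They contain no multiple of $\tau_0$, nor any one prescribed time $t_\ep$.
\item[(ii)] During an encounter with $c$, the other scatterers exert a force at most $\ep^{-1/3}$. The angular momentum about $c$ varies by $o(\ep)$, and $|x(t)-c|\ge C^{-1}(\ep+|t-t_c|)$ for some time $t_c$.
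\item[(iii)] Distinct encounters are separated by a time at least $\ell_5$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{liouville}, at a fixed time the particle is in $\K$ and within $2r_*$ of a scatterer with probability $O(r_*^2/\ep)=O(\ep^{0.98})$. Together with \eqref{energy} and conservation of energy, this gives (i).

Put $d_0=\ep^{0.55}$. Call $z\in\K$ obstructed if there is a scatterer $c$ within $3r_*$ of $x$, and another within $d_0$ of the orbit of $z$ in the field of $c$ alone, followed for a time $\ell_5$. By Mecke's formula this has probability $O(\ep^{-2}r_*^2\ell_5d_0)$. By \eqref{liouville}, the probability that $z(t)$ is obstructed at some multiple of $r_*/10$ is $O(\ep^{0.04-5\delta})$. We exclude this event.

During an encounter the other scatterers are then at distance at least $d_0/2$, and \eqref{far} bounds their force by $\ep^{-1/3}$. It follows that
\[
\tfrac d{dt}\big((x-c)\cdot v\big)=|v|^2+s\psi_\ep(x-c)+o(1)\ge C^{-1}.
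\]
Since $|x-c|\ge C^{-1}\ep$ by \eqref{energy}, this gives the lower bound in (ii). The angular momentum changes by $O(r_*^2\ep^{-1/3})=o(\ep)$.

Finally, start from the first multiple of $r_*/10$ after an encounter, and compare the motion with the outgoing orbit in the field of $c$ alone. Since $\int_0^\infty t\,\ep^a(r_*+t)^{-a-2}dt=o(1)$, Gronwall's inequality bounds their distance after a time $t$ by $Ct^2\ep^{-1/3}$, as long as it is less than $d_0/2$. For $t\le\ell_5$ this bound is $o(d_0)$ and $o(t)$. This proves (iii).
\end{proof}

\subsection{Averaging over the scatterers ahead}
Fix a scale $r\in[\ep,\ep^{4\delta}]$. Put $\ell=\ep^{-2\delta}\max(r,\sqrt\ep)$, and let $\tau=\tau(r)$ be the power of $2$ in $[\ep^{-\delta}\ell,2\ep^{-\delta}\ell)$. Thus $\tau=\tau_0$ for $r\le\sqrt\ep$.

Let $K$ be a large integer, to be fixed in Lemma \ref{l:past}. A function $W(\omega)$, bounded by a constant, is \emph{blind at $y$} if it depends on the scatterers in $D(y,10\ell)$ only through the sums $\sum p(c)$ over them, for polynomials $p$ of degree at most $K$.

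We single out a few scatterers that will smooth these sums. Let $P(c)$ be the vector of monomials of degrees $1,\dots,K$ in $(c-y)/\ell$, and let $e$ be a unit vector. A polynomial whose gradient vanishes on an open set is constant. Hence, for some $n$, the map
\begin{equation}\label{subm}
m(q)=P(q_1)+\dots+P(q_n)
\end{equation}
is a submersion at some $n$-tuple of distinct points of $D(y+3\ell e,\ell)$. Complete $m$ to a chart $(m,m')$ on a product of small disjoint discs around these points. Take smooth probability densities $\pi_i$ supported in the discs. After scaling by $\ell$, all these choices are independent of $\ep$.

Write $\omega$ as the union of independent Poisson processes with intensities $C^{-1}\mu_\ep\ell^2\pi_i$ and a remainder. Outside a negligible event all $n$ processes are nonempty, and we pick a point $q_i$ at random from each. We call $q=(q_i)$ the \emph{reservoir}. Given the other points $\omega^\circ$, the $q_i$ are independent with densities $\pi_i$. So $(m,m')$ has a fixed smooth, compactly supported density.

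\begin{lemma}\label{l:blind}
Let $W$ be blind at $y$, and put $G(c)=\EE\,W(\omega\cup c)$.
\begin{itemize}
\item[(a)] On $D(y,\ell)$ we have $G=G_0+O(\ep^{10})$, where $|\nabla^kG_0|\le C_k\ell^{-k}$ for all $k$. On $D(y,\ep^\delta\ell)$ we have $G=\EE W+O(\ep^\delta)$.
\item[(b)] If $c_0\in D(y,\ell)$ and $c(q)$ is a $C^1$ map into $D(y,\ell)$, both possibly depending on $\omega^\circ$, then
\[
\big|\EE\big[W(\omega\cup c(q))-W(\omega\cup c_0)\,\big|\,\omega^\circ\big]\big|\le C\sup_q\big(|c(q)-c_0|/\ell+|\nabla_qc|\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Given $\omega^\circ$, we have $W(\omega\cup c)=H(P(c)+m)$ with $H$ bounded. Moving the derivatives onto the density of $m$ proves the first part of (a). In particular $G$ varies by $O(\ep^\delta)$ on $D(y,\ep^\delta\ell)$. By Mecke's formula its average there is $\EE[WN]/\EE N$, where $N$ counts the scatterers in that disc. Since $\EE N\ge C^{-1}\ep^{-2\delta}$, this average is $\EE W+O(\ep^\delta)$.

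In (b) we may assume that the supremum is small. At fixed $m'$, make the change of variables $m\mapsto m+P(c(q))-P(c_0)$. Its $C^1$ distance from the identity is at most a constant times the supremum, and so is the resulting change of the density in $L^1$.
\end{proof}

Let $\F_u$ be generated by $z|_{[0,u]}$ and by the scatterers within $\tau/20$ of $x([0,u])$. The next lemma is the only place where the noise is needed.

\begin{lemma}\label{l:past}
Let $K$ be large in terms of $\kappa$ and $\delta$. Let $u=(j-1)\tau$ and $t\in[\tau,2\tau]$. Let $h$ be $\F_u$-measurable, bounded by $1$, and zero unless $I_j$ is fresh. Then there is a function $W(z,\omega)$, blind at $x+tv$ for each $z=(x,v)$ and zero for $|v|<1/2$, such that
\[
\EE[h\,G(z(u),\omega)]=\int_\K\EE[WG]\,dz+O(\ep^{10})\Big(\int_\K\EE G^2dz\Big)^{1/2}
\]
for every $G$. The function $G$ may also depend on the increments of $\beta$ after $u$.
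\end{lemma}

\begin{proof}
The flow preserves volume, so we can use $z=z(u)$ as the integration variable. This gives an exact identity. Its weight $W_0(z,\omega)$ is the average, over the noise, of $h$ times the initial density, both evaluated on the backward path from $z$. That path solves \eqref{noisy} with the drift reversed.

Put $y=x+tv$. When $h\ne0$, the path stays in $\K$ and at distance at least $\tau/10$ from $y$. Moreover, $h$ does not involve the scatterers in $D(y,10\ell)$ directly. For each such scatterer, replace $\nabla\psi_\ep(x'-c)$ by its Taylor polynomial of degree $K$ in $c$ around $y$. The resulting weight $W$ is blind at $y$.

Outside a negligible event there are at most $\ep^{-2}$ such scatterers. The force then changes by at most $C\ep^{K\delta-3}$ for $|x'-y|\ge\tau/10$. Stop both diffusions when they leave this region or $\K$. By Girsanov's theorem and Pinsker's inequality, their laws differ in total variation by at most $C\sigma^{-1}\ep^{K\delta-3}$. Choose $K$ so that this is $O(\ep^{10})$.
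\end{proof}

For $r\le\sqrt\ep$ we need to replace the true motion by free flight inside a sum over scatterers. A \emph{kernel} is a function $k(y,v)$ supported in
\[
\{y_1\ge r,\ |y|\le100r\}\times\{1/4\le|v|\le4\},
\]
together with a majorant $k^*(y)\ge|k|+|\nabla_vk|$. Put
\[
g(z)=\sum_{c\in\omega}k\big(\Rot_v^{-1}(c-x),v\big),\qquad\|k\|=\mu_\ep\int k^*,\qquad e_r=(\ep/r)^a+\ep^{a/2-2C_1\delta},
\]
where $C_1$ is a large numerical constant. Let $g^+$ be the same sum with $|k|$ in place of $k$.

\begin{lemma}\label{l:main}
Let $r\le\sqrt\ep$ and $t\in[\tau,2\tau]$, and fix the noise path. If $W(z,\cdot)$ is blind at $x+tv$ for each $z$, then
\begin{equation}\label{free}
\Big|\int_\K\EE\big[W\big(g(\Phi^tz)-g(x+tv,v)\big)\big]dz\Big|\le C\|k\|e_r .
\end{equation}
Moreover, with $Q=Cn_r\,r\sup k^*$, where $n_r=1$ for $r\le\ep^{0.9}$ and $n_r\la1$ otherwise,
\begin{equation}\label{clip}
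\begin{gathered}
\int_\K\EE\,g^+(\Phi^tz)\,dz\le C\|k\|,\\
\int_\K\EE\Big(\int_\tau^{2\tau}g^+(\Phi^{t}z)\,dt-Q\Big)_+dz\le C\tau\|k\|e_r .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Preservation of volume and stationarity give, for every $x$ and $t\ge0$,
\begin{equation}\label{mass}
\int_{\R^2}\EE\,g^+(\Phi^t(x,v))\,dv=\mu_\ep\iint|k|\,dy\,dv .
\end{equation}
To see this, integrate $x$ over a unit square and split according to the lattice square containing the final position. This proves the first bound in \eqref{clip}. It also proves the other assertions unless $e_r$ is small, which we now assume.

\emph{Step 1: a good event.} Fix $z$ with $1/4\le|v|\le4$, and choose coordinates in which $x=0$ and $v=|v|e_1$. For a scatterer $c'\in D=D(0,100\tau)$, let $\rho(c')$ be the smaller of $\sqrt\ep$ and its distance from the first axis. Let $\rho_1\le\rho_2$ be the two smallest values, equal to $\sqrt\ep$ by default, and let $c_1$ realize $\rho_1$. Put $A=\tau\ep^a\rho_1^{-1-a}$.

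Let $\A$ be the following event. The disc $D$ contains $\la1$ scatterers. The field of those outside $D$ is $\la\ep^{(a-1)/2}$ on $D(0,50\tau)$, and its gradient is $\la\ep^{a/2-1}$ there. Finally, for a small constant $b_0$,
\begin{equation}\label{good}
\rho_1\rho_2^a\ge\ep^{1/2+a-C_1\delta},\qquad(1+A)e_r\le b_0 .
\end{equation}
The conditions preceding \eqref{good} fail only on a negligible event, by Lemma \ref{l:field}. The values $\rho(c')/\sqrt\ep$ below $1$ form a Poisson process of intensity $\la1$. Counting points and pairs, and using $a<1$, shows that the first inequality in \eqref{good} fails with probability $\la\ep^{a/2-C_1\delta}$. When it holds, $\rho_1\ge\ep^{(1+a)/2}$, and the expectation of $A$ on this event is $\la\ep^{a(1-a)/2}$. With Markov's inequality we obtain
\begin{equation}\label{goodprob}
\PP(\A^c)\le Ce_r,\qquad\EE[A\one_\A]\le1,\qquad\EE(\ep/\rho_1)^a\la\ep^{a/2}.
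\end{equation}
Take the reservoir for the point $tv$, with $e=e_2$. It lies in $D$, at distance at least $2\ell$ from the axis. So $\A$, $\rho_1$ and $\rho_2$ do not depend on $q$.

\emph{Step 2: a comparison trajectory.} On $\A$, add a scatterer at an arbitrary point $c\in\R^2$, and give it the potential $\psi_{\ge(r+t-u)/10}$ at time $u\in[0,t]$. Let $(X,V)$ be the resulting motion from $z$. We claim that
\begin{equation}\label{dev}
\begin{gathered}
|V(u)-v|-C(\ep/r)^a\la(\ep/\rho_1)^a,\\
|X(u)-uv|\la\sqrt\ep\,(\ep/\rho_1)^a\le\ep^{C_1\delta}\rho_2,
\end{gathered}
\end{equation}
and that $|X(u)-c'|\ge\rho(c')/2$ for all $c'\in\omega\cap D$.

We argue by continuity in $u$. Suppose that so far the distance bounds hold and $|V-v|\le1/100$. Then $|X(u)-c'|\ge C^{-1}(\rho(c')+|u-u_{c'}|)$ for some $u_{c'}$, so $c'$ changes the velocity by at most $C(\ep/\rho(c'))^a$. The added scatterer changes the velocity by at most $C(\ep/r)^a$, and the position by at most
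\[
C\int_0^t(t-u)\,\ep^a(r+t-u)^{-a-1}du\le C\ep^a\tau^{1-a}\la\ep^{(1+a)/2}.
\]
The outer field and $B$ change the velocity by $\la\ep^{a/2}$. This gives \eqref{dev}, whose last inequality comes from \eqref{good}. The velocity bound is thus improved, and so is the distance bound for every $c'\ne c_1$.

Suppose that $|X(u)-c_1|\le\rho_1$ at the current time $u$. Then $|X(u')-c_1|\ge C^{-1}(\rho_1+u-u')$ for $u'\le u$. So $c_1$ has also displaced the particle by only $C\ep^a\tau^{1-a}$. Hence
\[
|X(u)-uv|\la\sqrt\ep(\ep/\rho_2)^a\le\ep^{C_1\delta}\rho_1,
\]
which improves the remaining bound and proves the claim.

\emph{Step 3: derivatives.} Along $X$ the gradient of the force is bounded by $m_0+m_1$. Here $m_1(u)=C\ep^a(\rho_1+|u-u_1|)^{-a-2}$ comes from $c_1$, and $m_0$ comes from everything else, including $c$. We have $\tau\int m_1\le CA$. The integral $\int|u-u_1|m_1$ is $O((\ep/\rho_1)^a)$, hence small. So is $\int(r+t-u)m_0$, because $(\ep/r)^a$ is small and $\ep^{1/2+a}\rho_2^{-1-a}\le\ep^{C_1\delta}$ by \eqref{good}.

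A variation $X'$ of the trajectory caused by a variation $F'$ of the force satisfies
\[
|X'(u)|\le\int_0^u(u-u')\big((m_0+m_1)|X'|+|F'|\big)\,du' .
\]
Use the supremum norm with the increasing weight $1+8(u-u_1)_+\int m_1$. Since $u-u'\le(u-u_1)_++(u_1-u')_+$, the integral operator has norm at most $1/2$. Inserting the resulting bound in the equation for $V'$ gives
\[
|X'(t)|+r|V'(t)|\le C(1+A)\int_0^t(r+t-u)|F'|\,du .
\]
Differentiation in $c$ gives $|F'|\le C\ep^a(r+t-u)^{-a-2}$, and differentiation in $q$ gives $|F'|\le C\ep^a\ell^{-a-2}$. Therefore
\begin{equation}\label{deriv}
|\nabla_{c,q}X(t)|+r|\nabla_{c,q}V(t)|\le C(1+A)e_r .
\end{equation}

\emph{Step 4: a change of variables.} For $|y|\le100r$, the map $c\mapsto X(t)+\Rot_{V(t)}y$ is a contraction of $\R^2$, by \eqref{deriv} and \eqref{good}. Let $c(y,q)$ be its fixed point. The map $y\mapsto c(y,q)$ is injective, with Jacobian $1+O((1+A)e_r)$, and
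\[
|\nabla_qc|\le C(1+A)e_r,\qquad|c(y,q)-tv-y|\la\sqrt\ep\,(\ep/\rho_1)^a .
\]
Let $(X^c,V^c)$ be the comparison trajectory for the configuration $\omega\setminus c$ and the added point $c$. Define
\[
g^\circ(t)=\sum_{c\in\omega}\one_\A(\omega\setminus c)\,k\big(\Rot_{V^c(t)}^{-1}(c-X^c(t)),V^c(t)\big).
\]
If a term is nonzero, then $c$ is at least $r$ ahead of $X^c(t)$, so $|X^c(u)-c|\ge r+(t-u)/5$ for $u\le t$. The comparison trajectory is then the true one. Thus every nonzero term of $g^\circ(t)$ is a term of $g(\Phi^tz)$.

Apply Mecke's formula and change variables from $c$ to $y$. Replace the Jacobian by $1$ and $V$ by $v$. Then replace $c(y,q)$ by $tv+y$ inside $W$, using Lemma \ref{l:blind}(b), and finally drop $\one_\A$. By \eqref{goodprob} and \eqref{dev}, each step costs $O(\|k\|e_r)$. Hence
\begin{equation}\label{goodpart}
\EE[Wg^\circ(t)]=\mu_\ep\int k(y,v)\,\EE W(\omega\cup(tv+y))\,dy+O(\|k\|e_r).
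\end{equation}
The main term is $\EE[Wg(tv,v)]$.

\emph{Step 5: the remaining terms.} Put $g^\circ=0$ for the other values of $v$. Apply \eqref{goodpart} with $W=1$ and the kernel $|k|$, integrate in $v$, and subtract from \eqref{mass}. The terms of $g^+(\Phi^tz)$ not represented in $g^\circ(t)$ have integrated expectation $O(\|k\|e_r)$. This proves \eqref{free}.

For \eqref{clip}, it remains to bound the time integral of the represented terms by $Q$. Up to the last time at which a given $c$ is represented, the true velocity is within $1/100$ of $v$. So $c$ is represented for a total time at most $Cr$. There are $\la1$ such scatterers. If $r\le\ep^{0.9}$, then $r=o(\rho_2)$, and by \eqref{dev} a represented $c$ is closer to the axis than $\rho_2(\omega\setminus c)$. In that case there are at most two of them.
\end{proof}

\subsection{The distant scatterers}
Let $S=S_J$ be the first of the following times: $T$, the exit time from $\K$, and the starting time of the $(J+1)$-th non-fresh block for any of the lengths $\tau(r)$.

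\begin{lemma}\label{l:soft}
There is $\gamma>0$ such that, for every smooth vector function $b$ supported in $\{1/4\le|v|\le4\}$ and every $R=2^k$,
\[
\limsup_{\ep\to0}\EE\sup_{t\le S_J}\Big|\int_0^tb(v)\cdot E_{\ge R\ep}(x)\,dt'\Big|\le C_JR^{-\gamma}.
\]
\end{lemma}

\begin{proof}
For $s>1$, \eqref{liouville} gives the bound $C\mu_\ep\int|\nabla\psi_{\ge R\ep}|=CR^{1-s}$. Suppose that $s\le1$, and put $\gamma=(a-1/2)/2$. We use the seminorm
\[
\|Y\|_*=\sup_\pi\EE\Big(\sum_{I\in\pi}(\osc_IY)^2\Big)^{1/2},
\]
where $\pi$ runs over deterministic partitions of $[0,T]$. It dominates the expected oscillation, is dominated by the expected total variation, and decreases under stopping. For a martingale it is at most $C\|Y(T)\|_{L^2}$.

Let $g(t)$ be adapted, and put $X_j=\int_{I_j}g$ and $X_j^+=\int_{I_j}|g|$. For any $Q>0$,
\begin{equation}\label{blocks}
\begin{split}
C^{-1}\Big\|\int_0^{\cdot\wedge S}g\Big\|_*\le{}&\EE\sum_{j\ \rm fresh}\big|\EE[X_j|\F_{(j-1)\tau}]\big|+\EE\sum_j(X_j^+-Q)_+\\
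&+\Big(Q\,\EE\sum_jX_j^+\Big)^{1/2}+JQ,
\end{split}
\end{equation}
where all sums are restricted to $(j-1)\tau<S$. Indeed, multiplying $g$ on $I_j$ by $\min(1,Q/X_j^+)$ costs the second term. The non-fresh blocks then cost $JQ$. On fresh blocks, subtracting the conditional expectations costs the first two terms. What remains are two martingales, for even and odd $j$, and the oscillations within blocks. They are all bounded by the third term.

We now estimate $Y_r(t)=\int_0^{t\wedge S}b(v)\cdot E_r(x)\,dt'$ for $r=2^k\ep$.

\emph{Scales $r\le\sqrt\ep$.} Put $g(z)=b(v)\cdot E_r(x+16rv)$. Let $n(x)$ count the scatterers within $200r$ of $x$. If $t+16r\le S$, then $g(z(t))$ differs from the integrand of $Y_r$ at time $t+16r$ by at most
\[
C\ep^ar^{-a-1}\int_t^{t+16r}n(x(t'))\big(1+|E(x(t'))|\big)\,dt' .
\]
Mecke's formula and Lemma \ref{l:field} give
\[
\EE[n(0)(1+|E(0)|)]\le C(r/\ep)^{1-a}+Cr^2\ep^{(a-3)/2}\le C(r/\ep)^{1-a}.
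\]
By \eqref{liouville}, the total expected error is $O((\ep/r)^{2a-1})$. The interval $[0,16r]$ contributes $O(r(r/\ep)^{1-a})$. So it suffices to apply \eqref{blocks} to $g(z(t))$.

The function $g$ comes from a kernel with $\|k\|\le C(r/\ep)^{1-a}$, and we take $Q=Cn_r(\ep/r)^a$. For $W$ blind at $x+tv$, Lemma \ref{l:blind}(a), Taylor's formula and \eqref{moments} give $\EE[Wg(x+tv,v)]=O(\ep)$. Apply Lemma \ref{l:past} with $h$ the sign of the conditional expectation, and then \eqref{free}. This bounds the first term of \eqref{blocks} by $C\|k\|e_r+C\ep$. The second and third terms are controlled by \eqref{clip}, and $I_0$ contributes $O(\tau\|k\|)$. Since
\[
\|k\|e_r\le C(\ep/r)^{2a-1}+C\ep^{a-1/2-2C_1\delta},\qquad Q\|k\|\le Cn_r(\ep/r)^{2a-1},
\]
we obtain $\|Y_r\|_*\le C_J(\ep/r)^\gamma$.

\emph{Scales $\sqrt\ep<r\le\ep^{4\delta}$.} Take $g(t)=\one(t<S)\,b(v)\cdot E_r(x)$. By Lemma \ref{l:field}, $|E_r|+r|\nabla E_r|\la\ep^{a-1/2}r^{-a}$, and we let $Q$ be $C\tau$ times this bound. The last three terms of \eqref{blocks} are then $\la J(\ep/r)^{a-1/2}$.

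Let $\bar X_j$ be the integral of $b(v)\cdot E_r$ along $\mathcal S_j$, at the velocity $v((j-1)\tau)$. Lemmas \ref{l:past} and \ref{l:blind}(a), with \eqref{moments}, show that $\bar X_j$ contributes $O(\ep\tau)$ to the first term. If $(j+1)\tau\le S$, then
\[
|X_j-\bar X_j|\la\ep^{a-1/2}r^{-a}\,\tau\,\osc_{I_{j-1}\cup I_j}v .
\]
The at most two other blocks cost $CQ$. By the Cauchy--Schwarz inequality,
\[
\|Y_r\|_*\la J(\ep/r)^{a-1/2}\big(1+\|v(\cdot\wedge S)\|_*\big).
\]

The scales above $\ep^{4\delta}$ produce a force $\la\ep^{a-1/2}$. Summing over all scales, we have shown that
\begin{equation}\label{boot}
\Big\|\int_0^{\cdot\wedge S}b(v)\cdot E_{\ge R\ep}\Big\|_*\le C_JR^{-\gamma}+o(1)\big(1+\|v(\cdot\wedge S)\|_*\big).
\end{equation}

It remains to bound $\|v(\cdot\wedge S)\|_*$, which is finite for each $\ep$. Let $\chi_1$ be smooth, equal to $1$ on $\{1/2\le|v|\le3\}$ and supported in $\{1/4\le|v|\le4\}$. Write
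\[
E=\chi_1(v)E_{\ge\ep}+(1-\chi_1(v))E_{\ge\ep}+E_{<\ep}.
\]
The first term is covered by \eqref{boot}. By \eqref{liouville}, the time integral of $|E_{<\ep}|$ has bounded expectation. If $|v|<1/2$ before $S$, the sum in \eqref{energy} is at least $1/8$. By \eqref{liouville} and Mecke's formula, the middle term therefore contributes at most
\[
C\mu_\ep\int_{|y|\le r_*}\psi_\ep(y)\big(|\nabla\psi_{\ge\ep}(y)|+\ep^{(a-1)/2}\big)\,dy\le C,
\]
where we used $a>1/2$. Thus $\|v(\cdot\wedge S)\|_*\le C_J+o(1)\|v(\cdot\wedge S)\|_*$, and the lemma follows from \eqref{boot}.
\end{proof}

\subsection{The close collisions}\label{ss:close}
From now on blocks have length $\tau=\tau_0$ unless stated otherwise. We mark each encounter by its starting time and by its impact parameter $\rho$, defined as the angular momentum at that time divided by $\ep|v_0|$. Given $v_0$, let $\Xi'$ be an independent Poisson process of intensity $\mu|v_0|\,dt\,d\rho$. Let $\Xi_\ep$ consist of the marks of the encounters in fresh blocks and of the points of $\Xi'$ in non-fresh blocks.

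\begin{lemma}\label{l:poisson}
The pair $(z_0,\Xi_\ep)$ converges in law to $(z_0,\Xi)$, for the vague topology on $[0,T]\times\R$.
\end{lemma}

\begin{proof}
Let $\varphi(t,\rho)\ge0$ be continuous, with compact support and small supremum. It suffices to compute the limit of $\EE[h(z_0)\prod_{\Xi_\ep}(1-\varphi)]$ for bounded continuous $h$, since a Laplace transform on an interval determines the law.

Put $r=r_*/10$, and take a continuous probability density $\varpi$ supported in $[1,2]$. On $I_j$ use the kernel
\[
k(y,v)=\chi_1(v)\,|v|\,r^{-1}\varpi(y_1/r)\,\varphi(j\tau,y_2/\ep),
\]
and let $X_j=\int_{I_j}g(z(t))\,dt$. By Lemma \ref{l:enc}, with probability tending to one each block contains at most one encounter, and no encounter straddles two blocks. During an encounter with bounded $\rho$, the coordinate $y_1$ crosses $[r,2r]$ once, at speed $|v_0|+o(1)$, while $y_2/\ep=\rho+o(1)$. So $X_j=\varphi(j\tau,\rho)+o(1)$ if the block contains such an encounter, and $X_j=0$ if it contains no encounter meeting the support of $k$. By \eqref{clip}, the number of encounters with bounded $\rho$ is tight.

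Let $Z_j=\min(X_j,1)$ on fresh blocks. On the others let $Z_j=1-\prod(1-\varphi)$, the product being over the points of $\Xi'$ in the block. Put $m_j=\tau\mu|v_0|\int\varphi(j\tau,\rho)\,d\rho$, and include the past of $\Xi'$ in the filtration. Here $\|k\|=O(1)$, $e_r\to0$, and $Q\le1$ because $\varphi$ is small. Lemmas \ref{l:past}, \ref{l:main} and \ref{l:blind}(a), together with Lemma \ref{l:enc}(i), give
\[
\sum_j\EE\big|\EE[Z_j-m_j\,|\,\F_{(j-1)\tau}]\big|\to0 .
\]
The products $P_j=\prod_{i\le j}(1-Z_i)/(1-m_i)$ are uniformly bounded, and
\[
P_j-P_{j-1}=P_{j-1}(m_j-Z_j)/(1-m_j).
\]
Replace $P_{j-1}$ on the right by $P_{j-2}$, which is $\F_{(j-1)\tau}$-measurable. The total expected error is at most $C\tau+C\,\EE\sum_jP_{j-2}Z_{j-1}Z_j$. The last sum is bounded, since $\sum_jZ_{j-1}\prod_{i\le j-2}(1-Z_i)\le1$. It vanishes with probability tending to one, by Lemma \ref{l:enc}(iii) and the independence of $\Xi'$. So the final product has conditional expectation $1+o(1)$ given $z_0$, in $L^1$. This gives the Poisson formula
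\[
\lim\EE\Big[h(z_0)\prod_{\Xi_\ep}(1-\varphi)\Big]=\EE\Big[h(z_0)\exp\Big(-\mu|v_0|\iint\varphi\Big)\Big].\qedhere
\]
\end{proof}

Take $b(v)=-\chi_1(v)v^\perp/|v|^2$, and let $R$ be large. Define $\Theta_R(\rho)$ as $\Theta(\rho,|v_0|)$ minus the integral of $-b(v)\cdot\nabla\psi_{\ge R\ep}$ along the whole two-body orbit with impact parameter $\ep\rho$. This function does not depend on $\ep$. It is odd, continuous modulo $2\pi$, and zero for $|\rho|\ge R$, and
\begin{equation}\label{thetaR}
|\Theta_R(\rho)-\Theta(\rho,|v_0|)|\le C(R+|\rho|)^{-a}.
\end{equation}
At distance more than $R\ep$ from all scatterers, $\dot\vartheta=-B+b(v)\cdot E_{\ge R\ep}$. Only encounters with $|\rho|\le R+1$ come closer. After scaling by $\ep$, Lemma \ref{l:enc}(ii) shows that the motion near the scatterer is then an $o(1)$ perturbation of the two-body motion. Hence, for fixed $R$ and for $t$ outside the encounters,
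\begin{equation}\label{angle}
\vartheta(t)=\vartheta_0-Bt+\sum_{\text{encounters before }t}\Theta_R(\rho_i)+\int_0^tb(v)\cdot E_{\ge R\ep}\,dt'+o(1)
\end{equation}
modulo $2\pi$. The error is uniform in $t$ and tends to zero in probability.

\subsection{Control of the self-intersections}\label{ss:cross}
It remains to exclude close collisions in non-fresh blocks. We now take initial speeds in $[1,2]$.

For each dyadic time $u$, restart the process at $u$, and let $\Xi^u_\ep$ be the point process of Section \ref{ss:close} for the restarted path, with $L+3T$ in place of $L$. By \eqref{liouville} and Lemmas \ref{l:enc}(i) and \ref{l:poisson}, every limit law of $(z(u),\Xi_\ep^u)$ is at most $C$ times the law of $(z_0,\Xi)$, where $z_0$ is uniform in $\{|x|\le L+3T,\ 3/4\le|v|\le5/2\}$. The constant does not depend on $u$.

Let $\rho^\ep_i$ be the impact parameter of the encounter in the $i$-th non-fresh block, with $\rho_i^\ep=\infty$ if there is none. Pass to a subsequence and a Skorokhod representation such that the following converge almost surely: $z_0$, $\Xi_\ep$, all $(z(u),\Xi_\ep^u)$, the $\rho_i^\ep$ and the starting times of their blocks, the times $S_J$, and the errors in Lemma \ref{l:soft} and \eqref{angle}.

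We may also assume that Lemma \ref{l:enc} eventually holds. A fixed number of non-fresh blocks has total length $o(1)$. So we may assume that, for each $J$ and $R$, the first $J$ of them eventually contain no point of $\Xi'$ with $|\rho|\le R$, and likewise for the restarted processes.

Let $i$ be the first index for which $\rho_i^\ep$ has a finite limit $\rho_i$, and let $T_\ep$ be the starting time of that block. If there is no such index, let $T_\ep=T$. Write $T_*=\lim T_\ep$, and let $\bar z$ be built from $(z_0,\Xi)$ by \eqref{levy}.

Before $T_\ep\wedge S_J$, the encounters with $|\rho|\le R+1$ are eventually exactly the points of $\Xi_\ep$ in that range. Let $R=2^k\to\infty$ in \eqref{angle}. By Lemma \ref{l:soft} and the Borel--Cantelli lemma, the limiting supremum of the integral term tends to zero almost surely. By \eqref{thetaR} and Doob's inequality, the sums of $\Theta_R$ over $\Xi$ converge uniformly to the sum in \eqref{levy}.

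Thus \eqref{conv} holds on $[0,T_\ep\wedge S_J]$. Here $\mathcal C_\ep$ is the union of the encounters, $\lambda_\ep=\sqrt\ep$, $\lambda'_\ep=\ep^{\delta/2}$, and $\gamma_\ep$ matches the points of $\Xi_\ep$ with those of $\Xi$, for $|\rho|$ below a slowly growing bound. By \eqref{few}, at every length $\tau(r)$ the number of non-fresh blocks is bounded independently of $J$. For larger $J$ this forces $S_J\ge T_\ep$. So \eqref{conv} holds on $[0,T_\ep]$.

Suppose that the index $i$ exists. By \eqref{few}, $T_\ep$ is within $O(\tau_0)$ of $\Sigma_\ep\cup\{0\}$. It is not that close to $0$, since by \eqref{mass} an encounter with bounded $\rho$ occurs there with vanishing probability. It is not that close to the preimage of a jump time of $\bar v$ either. That preimage would be the time of another encounter, contradicting Lemma \ref{l:enc}(iii). Hence $\bar x(T_*)=\bar x(t')$ for some $t'<T_*$. Take the last such $t'$. By regularity, $\bar v$ is continuous at $T_*$.

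Let $h$ be a small power of $2$, and let $u$ be the first multiple of $h$ after $t'$. On $[u,T_*]$, the time $T_*$ is neither a jump time nor part of a crossing. By \eqref{few}, the block starting at $T_\ep$ is fresh for the process restarted at $u$. Every fresh block of the original process after $u+\tau_0$ is also fresh for the restarted one. So the limit $\Xi^u$ agrees with the shifted $\Xi$ before $T_*-u$, and it has the additional point $(T_*-u,\rho_i)$. The limit path $\bar z^u$ built from $(\bar z(u),\Xi^u)$ therefore satisfies
\[
|\bar x^u(T_*-u)-\bar x^u(0)|=|\bar x(t')-\bar x(u)|\le3h .
\]
Fix $R$ and $t_1>0$. Sum over the $O(1/h)$ possible values of $u$, and use the domination of the law of $\bar z^u$ and Mecke's formula. We get
\[
\PP\big(i\text{ exists},\ |\rho_i|\le R,\ T_*-t'\ge2t_1\big)\le\frac{CR}h\,\EE\int_{t_1}^T\one\big(|\bar x(t)-\bar x(0)|\le3h\big)\,dt .
\]
By Lemma \ref{l:regular} the right side tends to zero with $h$. So almost surely $i$ does not exist, and
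\begin{equation}\label{final}
\text{\eqref{conv} holds on the whole of $[0,T]$.}
\end{equation}
With probability tending to one $t_\ep$ lies outside the encounters, and almost surely $t$ is not a jump time of $\bar v$. Proposition \ref{p:noisy} follows. \qed

\section{Proof of Proposition \ref{p:shadow}}\label{s:shadow}

Condition on $z_0$, on $\beta$, on the scatterers outside $\Lambda$, and on the number of those inside. The positions $\mathbf c$ of the latter are then uniformly distributed. In this section $z=(x,w)$ with $w=v-\sigma\beta$. Consider
\[
\dot z=\V(z)+\theta\zeta(t),\qquad\V=(w,E(x)+Bw^\perp),\qquad\zeta=\sigma(\beta,B\beta^\perp).
\]
The value $\theta=0$ gives \eqref{motion}, and $\theta=1$ gives \eqref{noisy}. Put $n=\lceil\ep^{-3}\rceil$ and $t_j=jT/n$, and let $\Phi_j^\theta$ be the flow from $t_{j-1}$ to $t_j$. For $Z=(z_1,\dots,z_n)$ define
\[
\Psi_\theta(Z,\mathbf c)=\big(z_j-\Phi_j^\theta(z_{j-1};\mathbf c)\big)_{j=1}^n .
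\]
The unique zero $Z_\theta(\mathbf c)$ of this map is the sampled trajectory.

\begin{lemma}\label{l:onto}
There is a constant $C_3$ such that, for every sufficiently large $\kappa$, with probability tending to one
\[
|D\Psi_1^{\,T}p|\ge\ep^{C_3}|p|\quad\text{for all }p,\quad\text{at the point }(Z_1(\mathbf c),\mathbf c).
\]
Here $D$ is the derivative in both $Z$ and $\mathbf c$.
\end{lemma}

\begin{proof}
Let $\Pi(t,t')$ be the propagator of the equation linearized along the noisy path.

\emph{Step 1: growth over short times.} By Lemma \ref{l:enc}(iii), a time interval of length $2\ell_4$ consists of at most one encounter and two stretches without encounters. On a stretch, as long as the velocity is nearly constant, each scatterer changes it by at most $C(\ep/r_*)^a$. By Lemma \ref{l:field} and continuity, the velocity varies by $\la\ep^{0.005}$ in all. So the stretch lies within $o(d)$ of a segment, where $d=\ep^{0.502}$.

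A rectangle of sides $O(\ell_4)$ and $O(d)$ contains on average $\la\ep^{0.002}$ scatterers. By a union bound, with probability tending to one no such rectangle in $\Lambda$ contains more than a fixed number of them. So only boundedly many scatterers come within $d$ of the path during the interval. On each of the three pieces they satisfy $|x(t)-c|\ge C^{-1}(\ep+|t-t_c|)$ for some $t_c$. By \eqref{far}, the others contribute at most $\ep^{-0.8}$ to $\nabla E$. Therefore
\[
|\nabla E(x(t))|\le C\nu(t)^2,\qquad\nu(t)=\ell_4^{-1}+\sum(\ep+|t-t_c|)^{-1},
\]
with boundedly many terms in the sum. We have $|\dot\nu|\le\nu^2$ and $\int\nu\le C|\log\ep|$. Gronwall's inequality for $\nu|\delta x|+|\delta w|$ gives
\begin{equation}\label{growth}
\|\Pi(t,t')\|\le\ep^{-C}\qquad(|t-t'|\le2\ell_4),
\end{equation}
with $C$ independent of $\kappa$.

\emph{Step 2: control sites.} With probability tending to one there are times $s_1<s_2<\dots$, which cut $[0,T]$ into at most $1/\ep$ pieces of length at most $\ell_4$, with the following properties. During $J_i=[s_i-\ell_3,s_i+\ell_3]\subset[0,T]$, all scatterers are at distance at least $d$ from the particle. Outside $J_i$ we have $|x(t)-x(s_i)|>\ell_3/10$.

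Indeed, by \eqref{final}, Lemma \ref{l:tame} applies with $\lambda=\ell_3/10$. It then suffices to avoid the $O(N\ell_3)$-neighborhoods of $\Sigma_\ep$ and of the times $t_c$, and $\ell_3=o(\ell_4)$.

Fix $i$, and choose coordinates with $x(s_i)=0$ and $w(s_i)$ a positive multiple of $e_1$. Put $y=\ell_2e_2$. On $J_i$ the force is at most $\ep^{-1/3}$, so the path is within $o(\ell_2)$ of the first axis.

Let $k$ be large, and let $\iota$ be one of the multi-indices $(0,k)$ and $(1,k-1)$. By Lemma \ref{l:field}, there are scatterers $c_j\in D(y,\ell_1)$ within $o(\ell_1)$ of any finitely many prescribed points. The submersion property of \eqref{subm}, at scale $\ell_1$ and in degree $k$, then gives vectors $c_j'=O(\ell_1^{1-k})$ such that
\[
\sum_jc_j'\cdot\nabla P(c_j)=\partial^\iota P(y)\quad\text{for all polynomials $P$ of degree at most $k$.}
\]
Move these scatterers in the directions $(-1)^k\ep^{-s}\ell_2^{s+k}c_j'$. By Taylor's formula, for $|x-y|\ge\ell_2/2$ the first variation of the potential is
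\[
U_\iota(x)=\big(\partial^\iota|\cdot|^{-s}\big)\Big(\frac{x-y}{\ell_2}\Big)+O\Big(\ep^\delta\Big(\frac{\ell_2}{|x-y|}\Big)^{s+k}\Big),
\]
with the corresponding formula for the gradient. On the path outside the interior of $J_i$,
\begin{equation}\label{local}
|U_\iota|+\ell_2|\nabla U_\iota|\le C\ep^{k\delta}.
\end{equation}
Define
\[
\mathbf u_\iota=\int_{J_i}\Pi(s_i,t)\,\big(0,\nabla U_\iota(x(t))\big)\,dt,
\]
and use the coordinates $(\delta x/\ell_2,\delta w)$. Since $|\nabla E|\le\ep^{-0.8}$ on $J_i$, the propagator there differs from that of free flight by $o(1)$. So $\mathbf u_\iota$ is given, up to $o(1)$, by convergent integrals along the axis.

Let $I(h)=\int_\R\partial_2|(u,h)|^{-s}du$. For $h<0$ it is a nonzero multiple of $|h|^{-s}$, so none of its derivatives vanishes. Up to factors depending on the speed, the transverse components $(\delta x_2/\ell_2,\delta w_2)$ tend to
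\[
(0,I^{(k)}(-1))\quad\text{for }\iota=(0,k),\qquad(I^{(k-1)}(-1),0)\quad\text{for }\iota=(1,k-1).
\]
The vector $\ell_2\V(z(s_i))$ equals $(w(s_i),0)+o(1)$. Thus, in the original coordinates, the $4\times3$ matrix with columns $\V(z(s_i))$ and the two $\mathbf u_\iota$ has smallest singular value at least $\ep/C_k$.

\emph{Step 3: duality.} Suppose that $\max_j|p_j|=1$ and $|D\Psi_1^Tp|\le\ep^{C_3-2}$. It suffices to reach a contradiction. Define the covector $p(t)=p_j\Pi(t_j,t)$ on $(t_{j-1},t_j]$. It solves the adjoint equation between the times $t_j$. The components of $D\Psi_1^Tp$ in $Z$ are the jumps of $p(t)$ and its final value $p(T)$. Those in $\mathbf c$ are the integrals of $p(t)$ against the variations of $\V$.

Write $\approx$ for equality up to $O(\ep^{k\delta-C})$, where the exponent $C$ is independent of $k$ and $\kappa$. Take $C_3$, and then $\kappa$, large in terms of $k$. Then $p(T)\approx0$, and the jumps of $p(t)$ have total size $\approx0$. Up to the forcing $\zeta$, the vector $\V(z(t))$ solves the linearized equation. Hence $p(t)\V(z(t))\approx0$ for all $t$. Testing against the displacements of Step 2 and using \eqref{local} gives $p(s_i)\mathbf u_\iota\approx0$.

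Let $H=|w|^2/2+U(x)$. Then $dH\,\V=0$, and $dH(z(t))$ solves the adjoint equation up to the forcing. Also, by \eqref{local},
\[
dH(z(s_i))\,\mathbf u_\iota\approx\int_{J_i}w\cdot\nabla U_\iota\,dt\approx0 .
\]
So $p(s_i)$ and $dH(z(s_i))$ both nearly annihilate the same three independent vectors. Since $|dH(z(s_i))|\ge1/2$, we get $p(s_i)\approx\lambda_i\,dH(z(s_i))$ with bounded $\lambda_i$.

By \eqref{growth}, $p(t)\approx\lambda_i\,dH(z(t))$ for $|t-s_i|\le\ell_4$. Consequently $\lambda_i\approx\lambda_{i+1}$. The last $\lambda_i$ is $\approx0$, because $p(T)\approx0$. There are at most $1/\ep$ sites, so all $\lambda_i\approx0$, and $p(t)\approx0$ for every $t$. If $k\delta>C$, this is a contradiction.
\end{proof}

Let $\mathcal G$ be the set of $\mathbf c$ for which Lemmas \ref{l:field}, \ref{l:enc} and \ref{l:onto} hold, and for which no scatterer is within $\ep^3$ of $\partial\Lambda$. Its probability tends to one. On the open set where $D\Psi_\theta$ is onto, define the vector field
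\[
\mathcal W_\theta=-D\Psi_\theta^T\big(D\Psi_\theta D\Psi_\theta^T\big)^{-1}\partial_\theta\Psi_\theta .
\]
The function $\Psi_\theta$ is constant along its flow.

The time step is so small that $(T/n)\sup_\Lambda|\nabla E|\le1$. Hence, near the points $(Z_1(\mathbf c),\mathbf c)$ with $\mathbf c\in\mathcal G$, the first two derivatives of $\Psi_\theta$ are bounded by $\ep^{-C}$. Similarly, $\partial_\theta\Psi_\theta$ and its derivative are bounded by $\sigma\ep^{-C}$. The dimension is at most a power of $1/\ep$. By Lemma \ref{l:onto}, there is $C_4$, independent of large $\kappa$, such that
\[
|\mathcal W_\theta|+|\operatorname{div}\mathcal W_\theta|\le\sigma\ep^{-C_4}
\]
within distance $\ep^{C_4}$ of these points, for all $\theta\in[0,1]$.

Take $\kappa\ge2C_4+200$. The flow $\Gamma$ of $\mathcal W_\theta$ from $\theta=1$ to $\theta=0$ is then defined near these points. It is injective, moves them by $O(\ep^{100})$, and has Jacobian $1+O(\ep^{100})$. Since $\Psi_0\circ\Gamma=\Psi_1$,
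\[
\Gamma(Z_1(\mathbf c),\mathbf c)=\big(Z_0(\hat{\mathbf c}),\hat{\mathbf c}\big)
\]
for an injective map $\mathbf c\mapsto\hat{\mathbf c}$ from $\mathcal G$ to configurations in $\Lambda$.

The map $(Z,\mathbf c)\mapsto(\Psi_\theta,\mathbf c)$ is triangular with unit diagonal, so it preserves volume. In these coordinates $\Gamma$ fixes the first component. Hence $\mathbf c\mapsto\hat{\mathbf c}$ also has Jacobian $1+O(\ep^{100})$. It therefore carries the uniform law restricted to $\mathcal G$ to a measure that is at most $1+O(\ep^{100})$ times the uniform law.

The noiseless trajectory in $\hat{\mathbf c}$ is within $O(\ep^{100})$ of the noisy trajectory in $\mathbf c$ at the times $t_j$, and hence uniformly close to it on $[0,T]$. Removing the conditioning, and recalling that $\PP(\mathcal G)\to1$, proves the proposition. \qed

\appendix
\section{Self-intersections of the limit paths}\label{app}

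\begin{proof}[Proof of Lemma \ref{l:regular}]
We first show that $(\bar x(t),\bar\vartheta(t))$ has an absolutely continuous law for $t>0$.

In the Brownian case, $\partial_\vartheta$ and its first two brackets with $v\cdot\nabla_x-B\partial_\vartheta$ span the tangent space. H\"ormander's theorem then gives a density.

In the jump case, condition on the times of the jumps with $|\rho|\le R$, and on all the other jumps. The remaining angles have an absolutely continuous law, because $\Theta$ is analytic and nonconstant on each half-line. Changing one of them rotates the later path about the position of that jump. Infinitesimal rotations about three non-collinear points span the Lie algebra of Euclidean motions. So the law is absolutely continuous on the event that three of these positions are not collinear. This event has probability tending to one as $R\to\infty$, since the jump times are dense and the path is not contained in a line.

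Now fix rationals $0<u_1<u_2<T$. Condition on the path up to $u_1$, on $\bar\vartheta(u_2)$, and on the increments of the angle after $u_2$. The point $\bar x(u_2)$ still has an absolutely continuous law. The crossings in $[0,u_1]\times[u_2,T]$ are its preimages under the known Lipschitz map
\[
(t',t)\mapsto\bar x(t')-\big(\bar x(t)-\bar x(u_2)\big).
\]
The pairs for which $t'=0$, or for which $t$ or $t'$ is a jump time, form a null set, so their image is null. By the area formula, the pairs with parallel velocities also have a null image. Since $|\Theta|<\pi$, the path is almost surely regular, and it never returns to $\bar x(0)$.

The number of intervals needed to cut $[0,T]$ into pieces on which $\bar\vartheta$ oscillates by less than $\pi/4$ has finite expectation, locally uniformly in the speed. On each piece the path spends a time $O(h)$ in a disc of radius $h$. The time it spends in $D(\bar x(0),h)$ after $t_1$ vanishes for small $h$. Dominated convergence completes the proof.
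\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tame}]
The velocity $\bar v$ has one-sided limits and never reverses, so $\bar x$ is locally injective. The crossings thus form a compact set away from the diagonal. They are isolated by transversality, hence finite in number.

Choose $\eta>0$ much smaller than $1$, than the sines of the crossing angles, and than $\pi$ minus the largest jump of the angle. Cut $[0,T]$ into finitely many half-open intervals on which $\bar v$ oscillates by less than $\eta|\bar v|$. Let $w_i$ be a value of $\bar v$ on the $i$-th interval, and let $H_i$ be the closure of its preimage under $\gamma_\ep$ in $[0,T_\ep]$. For $t,t'\in H_i$, \eqref{conv} gives
\begin{equation}\label{piece}
x_\ep(t')-x_\ep(t)=(t'-t)w_i+O(\eta|t'-t|)+o(\lambda_\ep).
\end{equation}
This proves \eqref{straight} when $t$ and $t'$ lie in the same interval. It also covers adjacent intervals if the jump between them is less than $\eta$.

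If the jump is larger, put the common endpoint in $\Sigma_\ep$. Projecting \eqref{piece} on $w_i+w_{i+1}$ gives $|x_\ep(t')-x_\ep(t)|\ge C^{-1}|t'-t|-o(\lambda)$. So $|x_\ep(t')-x_\ep(t)|\le\lambda$ forces $t$ to be within $C\lambda$ of that endpoint.

Finally, let $H_i$ and $H_j$ be non-adjacent, and let $(t_*,t_*')$ minimize $|x_\ep(t)-x_\ep(t')|$ on $H_i\times H_j$. There is nothing to prove unless the minimum is at most $\lambda'_\ep$. In that case put $t_*$ and $t'_*$ in $\Sigma_\ep$. Since $x_\ep\to\bar x$ uniformly, they are within $o(1)$ of a crossing in $[0,T_*]$. The angle between the directions $w_i$ and $\pm w_j$ is then much larger than $\eta$. By \eqref{piece}, $|x_\ep(t)-x_\ep(t')|\le\lambda$ implies $|t-t_*|+|t'-t_*'|\le C\lambda$.
\end{proof}

\begin{thebibliography}{BMHH}
\bibitem[A]{A} N. Ayi, From Newton's law to the linear Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} 350 (2017), 1219--1274.
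\bibitem[BMHH]{BMHH} A. V. Bobylev, F. A. Maa\o, A. Hansen, E. H. Hauge, Two-dimensional magnetotransport according to the classical Lorentz model, \emph{Phys. Rev. Lett.} 75 (1995), 197--200.
\bibitem[BGS]{BGS} T. Bodineau, I. Gallagher, L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} 203 (2016), 493--553.
\bibitem[BBS]{BBS} C. Boldrighini, L. A. Bunimovich, Ya. G. Sinai, On the Boltzmann equation for the Lorentz gas, \emph{J. Stat. Phys.} 32 (1983), 477--501.
\bibitem[DP]{DP} L. Desvillettes, M. Pulvirenti, The linear Boltzmann equation for long-range forces: a derivation from particle systems, \emph{Math. Models Methods Appl. Sci.} 9 (1999), 1123--1145.
\bibitem[DR]{DR} L. Desvillettes, V. Ricci, A rigorous derivation of a linear kinetic equation of Fokker--Planck type in the limit of grazing collisions, \emph{J. Stat. Phys.} 104 (2001), 1173--1189.
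\bibitem[DGL]{DGL} D. D\"urr, S. Goldstein, J. L. Lebowitz, Asymptotic motion of a classical particle in a random potential in two dimensions: Landau model, \emph{Comm. Math. Phys.} 113 (1987), 209--230.
\bibitem[ET]{ET} M. Egginton, F. Theil, Long range particle dynamics and the linear Boltzmann equation, arXiv:1712.04557.
\bibitem[EK]{EK} S. N. Ethier, T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem[G]{G} G. Gallavotti, Rigorous theory of the Boltzmann equation in the Lorentz gas, Nota interna 358, Istituto di Fisica, Universit\`a di Roma, 1972.
\bibitem[GR]{GR} L. Greengard, V. Rokhlin, A fast algorithm for particle simulations, \emph{J. Comput. Phys.} 73 (1987), 325--348.
\bibitem[KP]{KP} H. Kesten, G. C. Papanicolaou, A limit theorem for stochastic acceleration, \emph{Comm. Math. Phys.} 78 (1980), 19--63.
\bibitem[K]{K} K. Kirkpatrick, Rigorous derivation of the Landau equation in the weak coupling limit, \emph{Commun. Pure Appl. Anal.} 8 (2009), 1895--1916.
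\bibitem[KR]{KR} T. Komorowski, L. Ryzhik, The stochastic acceleration problem in two dimensions, \emph{Israel J. Math.} 155 (2006), 157--203.
\bibitem[LP]{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem[LT]{LT} C. Lutsko, B. T\'oth, Diffusion of the random Lorentz process in a magnetic field, arXiv:2411.03984.
\bibitem[MN]{MN} M. Marcozzi, A. Nota, Derivation of the linear Landau equation and linear Boltzmann equation from the Lorentz model with magnetic field, arXiv:1507.02451.
\bibitem[Mo]{Mo} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.
\bibitem[NNS]{NNS} A. Nota, D. Nowak, C. Saffirio, Diffusion limit of the low-density magnetic Lorentz gas, arXiv:2412.11134.
\bibitem[NSS]{NSS} A. Nota, C. Saffirio, S. Simonella, Two-dimensional Lorentz process for magnetotransport: Boltzmann--Grad limit, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022), 1228--1243.
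\bibitem[NSV]{NSV} A. Nota, S. Simonella, J. J. L. Vel\'azquez, On the theory of Lorentz gases with long range interactions, arXiv:1707.04193.
\bibitem[S]{S} H. Spohn, The Lorentz process converges to a random flight process, \emph{Comm. Math. Phys.} 60 (1978), 277--290.
\end{thebibliography}

\end{document}
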